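\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\depth}{\operatorname{depth}}

\begin{document}

\title[Bundles with Prescribed Chern Classes]{Vector Bundles and Reflexive Sheaves with Prescribed Chern Classes}
\author{Claude}
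\date{Autonomous unpublished manuscript}

\begin{abstract}
An old problem asks which topological vector bundles on $\PP^n$ have an algebraic structure. We solve it for rank $r\ge n$, in every dimension $n$: all of them do. In particular, the Schwarzenberger congruences are the only restrictions on the Chern classes of an algebraic vector bundle of rank $n$ on $\PP^n$. For $n=2$ and $n=3$ this is due to Schwarzenberger and Vogelaar.

We deduce this from a theorem in which the rank and the dimension are independent. On a smooth quasi-projective variety over an infinite field, every class of rank $r\ge1$ in the Grothendieck group is the class of a sheaf of homological dimension at most $2$ which is locally free outside a closed subset of codimension at least $r+1$. This sheaf is torsion free if $r\ge2$ and reflexive if $r\ge3$. None of these bounds can be improved.
\end{abstract}

\maketitle

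\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$. Every algebraic vector bundle on $X$ has an underlying topological vector bundle, and a classification of algebraic bundles has to begin by deciding which topological types occur (see \cite{Sc} and \cite{OSS}, Chapter I, \S 6).

\begin{problem}\label{pb1}
Which topological complex vector bundles of rank $r$ on $X$ have an algebraic structure?
\end{problem}

When $r\ge n$, a topological bundle is determined by its class in topological $K$-theory. On $\PP^n$ it is therefore determined by its rank and its Chern classes $c_1,\dots,c_n\in\ZZ$. If we write $1+c_1h+\dots+c_nh^n=\prod_{i=1}^n(1+\delta_ih)$ with $\delta_i\in\CC$, the Chern classes which occur topologically are those that satisfy the \emph{Schwarzenberger conditions}
\begin{equation}\label{schw}
\sum_{i=1}^n\binom{\delta_i}{j}\in\ZZ\qquad\text{for }1\le j\le n
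\end{equation}
(see \cite{Hi}, Appendix One, and \cite{Th}). So Problem \ref{pb1} contains the following numerical problem.

\begin{problem}\label{pb2}
Let $c_1,\dots,c_n$ be integers satisfying (\ref{schw}). Are they the Chern classes of an algebraic vector bundle of rank $n$ on $\PP^n$?
\end{problem}

Complete answers are available in low dimension:
\begin{itemize}
\item on a surface, a topological bundle has an algebraic structure if and only if its first Chern class is algebraic (Schwarzenberger \cite{S});
\item on $\PP^3$, every topological bundle has an algebraic structure (Horrocks \cite{Ho1} and Atiyah and Rees \cite{AR} in rank $2$, Vogelaar \cite{V} in rank $3$);
\item on a threefold, a topological bundle has an algebraic structure if and only if its Chern classes are algebraic (B\u{a}nic\u{a} and Putinar \cite{BP1}, \cite{BP2}).
\end{itemize}
We know of no published answer to Problem \ref{pb2} for $n\ge4$. The recent progress in higher dimension concerns affine varieties. In particular, Asok, Bachmann and Hopkins \cite{ABH} have announced that every topological bundle on $\PP^n$ acquires an algebraic structure after pull-back to the Jouanolou device, an affine variety fibred over $\PP^n$ in affine spaces. This does not provide a bundle on $\PP^n$ itself.

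The difference between the affine and the projective case can be seen in the Grothendieck group $K_0(X)$. On an affine variety of dimension $n$, every class of rank $r\ge n$ is the class of a vector bundle, by Serre's splitting theorem \cite{Se}. On a projective variety one can still lower the rank of a bundle to $n$ by dividing it by copies of $\cO(-m)$ with $m\gg0$. But this changes the Chern classes by an amount which depends on $m$, and $m$ depends on the bundle.

Our main result (Theorem \ref{main}) overcomes this difficulty in all ranks. Let $X$ be a quasi-projective variety of dimension $n$ over an infinite field, and let $\xi\in K_0(X)$ be any class of rank $r\ge1$. We prove that
\begin{itemize}
\item[(1)] if $r\ge n$, then $\xi$ is the class of a vector bundle;
\item[(2)] if $X$ is smooth and $r$ is arbitrary, then $\xi$ is the class of a sheaf of homological dimension at most $2$ which is locally free outside a closed subset of codimension at least $r+1$. It is torsion free for $r\ge 2$ and reflexive for $r\ge3$.
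\end{itemize}

The proof starts from a matrix of monomials of constant rank. It is a weighted $q$-analogue of the matrices with which Boralevi, Faenzi and Lella \cite{BFL} generalized the Tango bundles \cite{Ta}; see Remark \ref{origin}. With the right weights, almost all the terms cancel in the class of its cokernel, and elementary transformations can replace what is left by any class we wish.

In Section \ref{appl} we apply the theorem. We answer Problem \ref{pb2} affirmatively for every $n$ (Theorem \ref{chern}). For $r\ge n$, we show that a topological bundle has an algebraic structure if and only if its class in $K$-theory is algebraic (Theorem \ref{top}). This condition always holds on projective spaces, flag varieties and smooth projective toric varieties. Finally, we show that the bounds in (1) and (2) are optimal (Proposition \ref{sharp}). Problem \ref{pb1} for $1<r<n$ is not settled here.

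\medskip
\noindent{\bf Notation:} The base field $k$ is infinite, of any characteristic. A \emph{variety} is an integral quasi-projective $k$-scheme. Throughout, $X$ is a variety of dimension $n\ge1$ with a very ample line bundle $\cO(1)$. We denote by $K_0(X)$ the Grothendieck ring of vector bundles on $X$ and we put
\[
t:=[\cO(-1)]\in K_0(X).
\]
If $X$ is smooth, every coherent sheaf has a class in $K_0(X)$. The fibre of a sheaf $F$ at a point $x$, not necessarily closed, is $F(x)=F\otimes k(x)$. The empty set has dimension $-\infty$.

\section{Classes and complexes. Generalities}

This section collects the standard facts on $K_0(X)$ that we need and introduces the complexes whose cokernels will be our sheaves.

\begin{proposition}\label{basic}
\begin{itemize}
\item[(a)] For every $r\ge0$ there are $\ell_0,\dots,\ell_r\in H^0(\cO(1))$ whose common zero locus has dimension at most $n-r-1$.
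\item[(b)] $(1-t)^{n+1}=0$ in $K_0(X)$.
\item[(c)] Every class of rank $0$ can be written as $[B]-e\,t^a$, where $B$ is a vector bundle of rank $e$ and $a\ge0$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Since $k$ is infinite and $\cO(1)$ is globally generated, we can choose each $\ell_i$ to be non-zero at the generic points of the common zero locus of $\ell_0,\dots,\ell_{i-1}$.

(b) For $r=n$ these sections have no common zero. Hence their Koszul complex, whose class is $(1-t)^{n+1}$, is exact.

(c) Write the class as $[B']-[B'']$. Choose an epimorphism $\cO(-a)^e\to B''$ with $a\ge0$, let $C$ be its kernel, and take $B=B'\oplus C$.
\end{proof}

\begin{definition}\label{good}
Let
\[
F_\bullet:\qquad F_2\xrightarrow{\ d_2\ }F_1\xrightarrow{\ d_1\ }F_0
\]
be a complex of vector bundles on $X$. Its \emph{class} is $[F_\bullet]=[F_0]-[F_1]+[F_2]$, its \emph{rank} $r$ is the rank of this class, and its \emph{cokernel} is $\coker d_1$. We call $F_\bullet$ \emph{good} if there is a closed subset $Z\subset X$ with $\dim Z\le n-r-1$ such that
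\begin{equation}\label{fibre}
0\longrightarrow F_2(x)\longrightarrow F_1(x)\longrightarrow F_0(x)
\end{equation}
is exact for every $x\in X\setminus Z$.
\end{definition}

The twist of a good complex by a line bundle is again good.

\begin{proposition}\label{coker}
Let $F_\bullet$ be a good complex of rank $r\ge1$, with cokernel $E$, and let $Z$ be as in Definition \ref{good}. Then $E$ is locally free of rank $r$ on $X\setminus Z$. Moreover:
\begin{itemize}
\item[(a)] If $r\ge n$, then $E$ is a vector bundle and $[E]=[F_\bullet]$.
\item[(b)] If $X$ is smooth, then $0\to F_2\to F_1\to F_0\to E\to0$ is exact, so that $[E]=[F_\bullet]$. The sheaf $E$ is torsion free if $r\ge2$ and reflexive if $r\ge3$.
\end{itemize}
\end{proposition}

\begin{proof}
On $X\setminus Z$, the exactness of (\ref{fibre}) says that $F_2$ is a subbundle of $F_1$ and that $F_1/F_2$ is a subbundle of $F_0$. This gives the first assertion. It also gives (a), because $Z$ is empty when $r\ge n$.

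(b) The map $d_2$ is injective, since it is so at the generic point. Let $s$ be a local section of $\ker d_1$. Outside $Z$ it is the image of a unique section of $F_2$. That section extends across $Z$, because $X$ is normal and $Z$ has codimension at least $r+1\ge2$. Hence $s$ lies in the image of $d_2$, and the sequence is exact.

For $x\in Z$, the Auslander--Buchsbaum formula now gives
\[
\depth E_x\ge\dim\cO_{X,x}-2\ge r-1.
\]
If $r\ge2$, no point of $Z$ is associated to $E$, so $E$ is torsion free. If $r\ge3$, then in addition $\depth E_x\ge2$ at every point of codimension at least $2$. A torsion free sheaf with this property on a normal variety is reflexive (\cite{H}, Proposition 1.3).
\end{proof}

\begin{definition}\label{defM}
A class in $K_0(X)$ is \emph{elementary} if it has the form $[B]-e\,t^a$, where $B$ is a vector bundle of rank $e$, $a\ge0$, and $B(a)$ is globally generated. We write $\cM$ for the set of finite sums of elementary classes, including $0$.
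\end{definition}

\begin{remark}\label{remM}
(a) Replacing $(B,a)$ by $(B(-1),a+1)$ shows that $t\cM\subset\cM$.

(b) The class $1-t$ is elementary. So $t^i(1-t)\in\cM$ for all $i\ge0$, and
\[
t^a-t^b=\sum_{a\le i<b}t^i(1-t)\in\cM\qquad\text{for }0\le a\le b.
\]
\end{remark}

\section{Classes of rank $r$. Existence}

Our aim in this section is to represent every class of rank $r\ge1$ by a good complex. The argument has three steps. First, for each $\lambda\ge1$, we construct a good complex with $F_0$ globally generated and with class
\[
t^{-\lambda r}\,(t^{-1}+\dots+t^{-r})-(1-t^\lambda).
\]
Next we show that any element of $\cM$ can be added to the class of such a complex. Finally, given a class $\zeta$ of rank $0$, we find $\lambda$ such that $(1-t^\lambda)+t^{-\lambda r}\zeta$ belongs to $\cM$. Adding this element and twisting by $\cO(-\lambda r)$ yields the class $t^{-1}+\dots+t^{-r}+\zeta$, which is an arbitrary class of rank $r$.

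Fix integers $r,\lambda\ge1$. As $k$ is infinite, we can choose $q\in k^*$ such that
\begin{equation}\label{q}
1,\,q,\,q^2,\dots,\,q^{\lambda r}\quad\text{are distinct.}
\end{equation}
Given polynomials $y=\sum_{i=0}^ry_iz^i$ and $v$ in one variable $z$, we put
\[
D_y(v):=y(z)\,v(qz)-y(q^\lambda z)\,v(z),\qquad
\kappa_y:=\prod_{a=0}^{\lambda-1}y(q^az).
\]
Thus
\begin{equation}\label{entries}
D_y(z^j)=\sum_{i=0}^r\,(q^j-q^{\lambda i})\,y_i\,z^{i+j}.
\end{equation}

\begin{proposition}\label{linalg}
Let $L\supset k$ be a field and let $P_m\subset L[z]$ be the space of polynomials of degree at most $m$. For every non-zero $y\in P_r$ there is an exact sequence
\[
0\longrightarrow L\xrightarrow{\ \kappa_y\ }P_{\lambda r}\xrightarrow{\ D_y\ }P_{\lambda r+r-1}.
\]
\end{proposition}

\begin{proof}
For $j\le\lambda r$, the monomial $z^{\lambda r+r}$ appears in (\ref{entries}) only when $(i,j)=(r,\lambda r)$, and then its coefficient is zero. So $D_y$ maps $P_{\lambda r}$ to $P_{\lambda r+r-1}$. The polynomial $\kappa_y$ is a non-zero element of $P_{\lambda r}$, and
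\begin{equation}\label{telescope}
y(z)\,\kappa_y(qz)=\prod_{a=0}^{\lambda}y(q^az)=y(q^\lambda z)\,\kappa_y(z),
\end{equation}
that is, $D_y(\kappa_y)=0$.

Let $v=\sum v_mz^m\in P_{\lambda r}$ be a non-zero element of $\ker D_y$, and let $i$ and $j$ be the orders of vanishing of $y$ and $v$ at $z=0$. The coefficient of $z^{i+j}$ in $D_y(v)$ is $(q^j-q^{\lambda i})y_iv_j$. Since $0\le j,\lambda i\le\lambda r$, condition (\ref{q}) forces $j=\lambda i$. Thus all non-zero elements of $\ker D_y$ have the same order of vanishing at $0$, and $\ker D_y$ has dimension one.
\end{proof}

We now give the coefficient $y_i$ the degree $i+1$.

\begin{proposition}\label{seed}
For all integers $r,\lambda\ge1$ there is a good complex of rank $r$ on $X$ of the form
\[
C_\bullet(r,\lambda):\qquad
\cO(-\lambda)\xrightarrow{\ d_2\ }\bigoplus_{j=0}^{\lambda r}\cO(j)\xrightarrow{\ d_1\ }\bigoplus_{m=1}^{\lambda r+r}\cO(m).
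\]
Its class is
\begin{equation}\label{seedclass}
[C_\bullet(r,\lambda)]=t^{-\lambda r}\,(t^{-1}+\dots+t^{-r})-(1-t^\lambda),
\end{equation}
and its cokernel has $\cO(1)$ as a direct summand.
\end{proposition}

\begin{proof}
Take $\ell_0,\dots,\ell_r$ as in Proposition \ref{basic}(a), let $Z$ be their common zero locus, and put
\[
y_i:=\ell_i^{\,i+1}\in H^0(\cO(i+1)),\qquad 0\le i\le r.
\]
We label the summand $\cO(j)$ of the middle term by $z^j$, and the summand $\cO(m)$ of the last term by $z^{m-1}$.

The coefficient of $z^j$ in $\kappa_y$ is a $k$-linear combination of products $y_{i_1}\cdots y_{i_\lambda}$ with $i_1+\dots+i_\lambda=j$. It is therefore a section of $\cO(j+\lambda)$, and we take it as the component $\cO(-\lambda)\to\cO(j)$ of $d_2$. Following (\ref{entries}), we let $d_1$ have the components
\[
(q^j-q^{\lambda i})\,\ell_i^{\,i+1}:\ \cO(j)\longrightarrow\cO(i+j+1),
\]
for $0\le i\le r$, $0\le j\le\lambda r$ and $(i,j)\ne(r,\lambda r)$. All the other components are zero.

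The identity (\ref{telescope}) holds over any commutative $k$-algebra, so $d_1d_2=0$. The rank of the complex is $(\lambda r+r)-(\lambda r+1)+1=r$. Let $x\notin Z$ and trivialize $\cO(1)$ near $x$. The polynomial $\sum y_i(x)z^i$ is not zero, and the fibre of the complex at $x$ is the sequence of Proposition \ref{linalg} with $L=k(x)$. Hence the complex is good.

In its class the summands $\cO(1),\dots,\cO(\lambda r)$ cancel, and we are left with (\ref{seedclass}). Finally, the only component of $d_1$ listed above with target $\cO(1)$ corresponds to $(i,j)=(0,0)$, and it vanishes. So this summand splits off from the cokernel.
\end{proof}

\begin{remark}\label{origin}
The operator $D_y$ is a $q$-analogue of the first transvectant $v\mapsto yv'-\lambda y'v$, whose kernel in characteristic zero is spanned by $y^\lambda$. On the projective space $\PP^r$ of all binary forms $y$ of degree $r$, the cokernel of the transvectant is a bundle of rank $r-1$. It is dual to the bundle $\mathcal W_{\lambda+1,r}$ of Boralevi, Faenzi and Lella (\cite{BFL}, Theorem 2), and for $\lambda=1$ it is a Tango bundle \cite{Ta}. The idea of giving the coordinates unequal degrees by means of a torus action goes back to Horrocks \cite{Ho2}, and Cascini \cite{C} applied it to Tango bundles. We use $q$-differences only in order to cover all characteristics. What matters for us is the choice of the degrees $1,2,\dots,r+1$, which produces the cancellation in (\ref{seedclass}), together with the freedom to let $\lambda$ grow.
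\end{remark}

\begin{example}
Take $X=\PP^2$, $r=2$, $\lambda=1$ and $\ell_i=X_i$. Then $d_2$ is the column $(X_0,X_1^2,X_2^3)$ and, after rescaling the rows,
\[
d_1=\begin{pmatrix}0&0&0\\ -X_1^2&X_0&0\\ -X_2^3&0&X_0\\ 0&-X_2^3&X_1^2\end{pmatrix}.
\]
The last three rows are the Koszul syzygies of these monomials, and the cokernel is $\cO(1)\oplus\cO(5)$. For arbitrary $\lambda$ the cokernel is $\cO(1)\oplus\cO(3\lambda+2)$. In degree $2$, the Chern character of (\ref{seedclass}) then gives the identity
\[
1+(3\lambda+2)^2=(2\lambda+1)^2+(2\lambda+2)^2+\lambda^2.
\]
\end{example}

The second step is a general position argument. It amounts to performing several elementary transformations, in the spirit of Maruyama \cite{M}, at the same time.

\begin{proposition}\label{add}
Let $F_\bullet$ be a good complex of rank $r\ge1$ with $F_0$ globally generated, and let $\beta\in\cM$. Then there is a good complex $F'_\bullet$ of rank $r$ with $F'_2=F_2$ and
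\[
[F'_\bullet]=[F_\bullet]+\beta,
\]
whose cokernel contains the cokernel of $F_\bullet$ as a subsheaf.
\end{proposition}

\begin{proof}
Write $\beta=\sum_{j=1}^s([B_j]-[A_j])$, where $B_j$ has rank $e_j\ge1$, $A_j=\cO(-a_j)^{e_j}$, $a_j\ge0$, and $B_j(a_j)$ is globally generated. Put $A=\bigoplus A_j$ and $B=\bigoplus B_j$. Since $a_j\ge0$, the bundle $\mathcal{H}om(A_j,F_0\oplus B_j)$ is globally generated. Choose a finite-dimensional space $W_j$ of sections which generates it, and put $W=\bigoplus W_j$. Every $w\in W$ defines a map $\varphi_w:A\to F_0\oplus B$ and a complex
\[
F'_\bullet:\qquad F_2\longrightarrow F_1\oplus A\longrightarrow F_0\oplus B,
\]
with maps $g\mapsto(d_2g,0)$ and $(f,\alpha)\mapsto(d_1f,0)+\varphi_w(\alpha)$. This complex has the required rank and class. We shall prove that a general $w$ gives the other properties.

Let $E$ be the cokernel of $F_\bullet$, let $Z$ be as in Definition \ref{good}, and put $X^\circ=X\setminus Z$. The map $\varphi_w$ induces
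\[
\psi_w:A\longrightarrow E\oplus B,
\]
and the cokernel of $F'_\bullet$ is $\coker\psi_w$. If $x\in X^\circ$ and $\psi_w$ is injective on the fibre $A(x)$, then the sequence (\ref{fibre}) for $F'_\bullet$ is exact. Indeed, if $(f,\alpha)$ maps to zero, then $\psi_w(\alpha)=0$. So $\alpha=0$ and $d_1f=0$, and $f$ comes from $F_2(x)$.

Let $Y\to X^\circ$ be the projective bundle of lines in $A$, and consider the closed subset
\[
\Gamma:=\{(x,[\alpha],w)\in Y\times W\ :\ \psi_w(\alpha)=0\}.
\]
We bound its dimension, working over the algebraic closure of $k$. For a non-empty subset $J\subset\{1,\dots,s\}$, put $e_J=\sum_{j\in J}e_j$, and let $Y_J\subset Y$ be the locally closed subset where the components $\alpha_j\in A_j(x)$ of $\alpha$ are non-zero exactly for $j\in J$. These subsets cover $Y$, and
\[
\dim Y_J=n+e_J-1.
\]
Fix $(x,[\alpha])\in Y_J$. For $j\in J$, evaluation at $\alpha_j\ne0$ maps $W_j$ onto $F_0(x)\oplus B_j(x)$. So the linear map $w\mapsto\psi_w(\alpha)$ has image
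\[
E(x)\oplus\bigoplus_{j\in J}B_j(x),
\]
which has dimension $r+e_J$. The part of $\Gamma$ lying over $Y_J$ has therefore dimension at most
\[
(n+e_J-1)+(\dim W-r-e_J)=\dim W+n-r-1.
\]
Consequently $\dim\Gamma_w\le n-r-1$ for all $w$ in a dense open subset of $W$, where $\Gamma_w$ is the fibre of $\Gamma$ over $w$.

Since $W_j$ generates $\mathcal{H}om(A_j,B_j)$ and $\rk A_j=\rk B_j$, the component $A\to B$ of $\varphi_w$ has non-zero determinant for all $w$ in another dense open subset. As $k$ is infinite, we can choose a $k$-point $w$ in both. The image $Z_w$ of $\Gamma_w$ in $X^\circ$ is closed. So $Z\cup Z_w$ is a closed subset of $X$, of dimension at most $n-r-1$, outside which (\ref{fibre}) is exact for $F'_\bullet$. Thus $F'_\bullet$ is good. Finally, $A\to B$ is injective as a map of sheaves, and hence so is $E\to\coker\psi_w$.
\end{proof}

The last step takes place inside the ring $K_0(X)$. It uses the product which underlies Prouhet's solution of the problem of equal sums of powers (see \cite{W}).

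\begin{proposition}\label{prouhet}
Let $\zeta\in K_0(X)$ have rank $0$. Then $\zeta+1-t^d\in\cM$ for all sufficiently large $d$.
\end{proposition}

\begin{proof}
Let $\cG$ be the set of classes $\eta$ with the following property: for every $a\ge0$ there is $b\ge a$ such that $\eta+t^a-t^b\in\cM$. By Remark \ref{remM}(b), any larger $b$ then works as well. So it suffices to prove that $\zeta\in\cG$.

Clearly $\cM\subset\cG$. The set $\cG$ is closed under addition, since
\[
(\eta+\eta')+t^a-t^{b'}=(\eta+t^a-t^b)+(\eta'+t^b-t^{b'}).
\]

We claim that $-t^j(1-t)\in\cG$ for every $j\ge0$. Given $a\ge0$, put $p=a+1$. By uniqueness of binary expansions,
\[
\prod_{i=0}^{n-1}\bigl(1-t^{2^ip}\bigr)=1+\sum_{m=1}^{2^n-1}\varepsilon_m\,t^{mp},\qquad\varepsilon_m=\pm1.
\]
The left hand side is a multiple of $(1-t)^n$, so by Proposition \ref{basic}(b) it is annihilated by $1-t$. Therefore
\[
-t^j(1-t)=\sum_{m=1}^{2^n-1}\varepsilon_m\,t^{j+mp}(1-t).
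\]
Put $b=j+2^np$. The exponents $j+mp$ are distinct and lie in the interval $[a,b)$. Hence
\[
-t^j(1-t)+t^a-t^b=\sum_{a\le i<b}\nu_i\,t^i(1-t)\qquad\text{with }\nu_i\in\{0,1,2\}.
\]
This class belongs to $\cM$, and the claim is proved.

By Proposition \ref{basic}(c), we can write $\zeta=[B]-e\,t^c$ with $e=\rk B$ and $c\ge0$. Choose $c'\ge c$ such that $B(c')$ is globally generated. Then
\[
\zeta=\bigl([B]-e\,t^{c'}\bigr)+e\sum_{c\le j<c'}\bigl(-t^j(1-t)\bigr)
\]
is a sum of elements of $\cG$.
\end{proof}

We need the same conclusion for the class $t^{-\lambda r}\zeta$ and $d=\lambda$. This does not follow directly, because the class now varies with $\lambda$.

\begin{proposition}\label{absorb}
Let $\zeta\in K_0(X)$ have rank $0$ and let $r\ge1$. For every sufficiently large multiple $\lambda$ of $n+1$,
\[
(1-t^\lambda)+t^{-\lambda r}\zeta\in\cM.
\]
\end{proposition}

\begin{proof}
In the ring $\ZZ[u]/((1-u)^{n+1})$ the element $u$ is a unit, and $1,u,\dots,u^n$ is a $\ZZ$-basis. So there are integers $\gamma_0,\dots,\gamma_n$, depending only on $n$ and $r$, such that
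\[
u^{-(n+1)r}=\sum_{i=0}^n\gamma_iu^i
\]
in this ring. Let $\lambda=(n+1)d$. Since $(1-t^d)^{n+1}=0$ in $K_0(X)$, we may substitute $u=t^d$, and we obtain $t^{-\lambda r}=\sum_{i=0}^n\gamma_it^{id}$. We also have $1-t^\lambda=\sum_{i=0}^nt^{id}(1-t^d)$. Hence
\[
(1-t^\lambda)+t^{-\lambda r}\zeta=\sum_{i=0}^nt^{id}\,\bigl(\gamma_i\zeta+1-t^d\bigr).
\]
The $n+1$ classes $\gamma_i\zeta$ do not depend on $d$. By Proposition \ref{prouhet}, all the classes $\gamma_i\zeta+1-t^d$ belong to $\cM$ when $d$ is large. We conclude by Remark \ref{remM}(a).
\end{proof}

The three steps combine to give our main result.

\begin{theorem}\label{main}
Let $X$ be a variety of dimension $n$ over an infinite field, and let $\xi\in K_0(X)$ be a class of rank $r\ge1$.
\begin{itemize}
\item[(1)] If $r\ge n$, then $\xi=[E]$ for a vector bundle $E$ on $X$.
\item[(2)] If $X$ is smooth, then $\xi=[E]$ for a coherent sheaf $E$ which is locally free outside a closed subset of codimension at least $r+1$ and which has a locally free resolution
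\[
0\longrightarrow F_2\longrightarrow F_1\longrightarrow F_0\longrightarrow E\longrightarrow0
\]
with $F_2$ a line bundle. The sheaf $E$ is torsion free if $r\ge2$ and reflexive if $r\ge3$.
\end{itemize}
\end{theorem}

\begin{proof}
The class $\zeta:=\xi-(t^{-1}+\dots+t^{-r})$ has rank $0$. By Proposition \ref{absorb} there is $\lambda\ge1$ such that
\[
\beta:=(1-t^\lambda)+t^{-\lambda r}\zeta\in\cM.
\]
The last term of the good complex $C_\bullet(r,\lambda)$ of Proposition \ref{seed} is globally generated. So Proposition \ref{add} gives a good complex $F'_\bullet$ of rank $r$, with $F'_2=\cO(-\lambda)$, whose class is
\[
[C_\bullet(r,\lambda)]+\beta=t^{-\lambda r}\,(t^{-1}+\dots+t^{-r}+\zeta)=t^{-\lambda r}\xi.
\]
Then $F_\bullet:=F'_\bullet\otimes\cO(-\lambda r)$ is a good complex of class $\xi$. By Proposition \ref{coker}, its cokernel $E$ has all the stated properties.
\end{proof}

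Letting $\lambda$ vary, we get many bundles in each class.

\begin{corollary}\label{many}
Let $X$ be smooth and projective, and let $\xi\in K_0(X)$ have rank $r\ge\max(n,2)$. Then there are infinitely many pairwise non-isomorphic vector bundles of class $\xi$.
\end{corollary}

\begin{proof}
Put $h=c_1(\cO(1))$. The cokernel of $C_\bullet(r,\lambda)$ is $\cO(1)\oplus T$, where $T$ is a vector bundle of rank $r-1$. By Proposition \ref{add}, the bundle $E$ constructed above contains $T(-\lambda r)$, and (\ref{seedclass}) gives
\[
c_1\bigl(T(-\lambda r)\bigr)=\Bigl((r-1)\lambda+\tbinom{r+1}{2}-1\Bigr)h.
\]
So $E$ has a subsheaf of slope at least $\lambda\deg(h^n)$. The slopes of the subsheaves of a fixed bundle are bounded above, while $\lambda$ can be taken arbitrarily large.
\end{proof}

\section{Chern classes and algebraic structures}\label{appl}

We now return to the two problems of the introduction. On $\PP^n$ we denote by $h$ the hyperplane class and we regard Chern classes as integers.

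\begin{theorem}\label{chern}
For integers $c_1,\dots,c_n$, the following are equivalent:
\begin{itemize}
\item[(a)] they satisfy the Schwarzenberger conditions (\ref{schw});
\item[(b)] they are the Chern classes of an algebraic vector bundle of rank $n$ on $\PP^n$;
\item[(c)] they are the Chern classes of a reflexive sheaf of rank $3$ on $\PP^n$ which is locally free outside a closed subset of codimension at least $4$;
\item[(d)] they are the Chern classes of a torsion free sheaf of rank $2$ on $\PP^n$ which is locally free outside a closed subset of codimension at least $3$.
\end{itemize}
\end{theorem}

\begin{proof}
The group $K_0(\PP^n)$ is free with basis $([\cO(1)]-1)^j$, $0\le j\le n$. So the Chern character identifies it with the lattice spanned by the elements $(e^h-1)^j$ in $\QQ[h]/(h^{n+1})$. A class of rank $r$ has Chern classes $c_1,\dots,c_n$ if and only if its Chern character is
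\[
r-n+\sum_{i=1}^ne^{\delta_ih}=r+\sum_{j=1}^n\left(\sum_{i=1}^n\binom{\delta_i}{j}\right)(e^h-1)^j.
\]
Hence, for each integer $r$, such a class exists if and only if (\ref{schw}) holds. This shows that each of (b), (c) and (d) implies (a). The converse implications follow from Theorem \ref{main} with $r=n$, $r=3$ and $r=2$.
\end{proof}

\begin{example}\label{point}
Let $\Lambda\subset\PP^n$ be a linear subspace of codimension $m$, $1\le m\le n$. Its class $[\cO_\Lambda]=(1-t)^m$ has Chern character $h^m$ plus terms of higher degree. So $c_i(\cO_\Lambda)=0$ for $0<i<m$ and $c_m(\cO_\Lambda)=(-1)^{m-1}(m-1)!$. Applying Theorem \ref{main} to the classes $n+N(1-t)^n$, $N\in\ZZ$, we obtain algebraic bundles of rank $n$ on $\PP^n$ with $c_1=\dots=c_{n-1}=0$ and with $c_n$ equal to any prescribed multiple of $(n-1)!$, positive or negative.
\end{example}

For the next result we recall two facts from topology. Let $M$ be a connected finite CW complex of dimension at most $2n$.
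\begin{itemize}
\item[(i)] Two complex vector bundles of rank $r\ge n$ on $M$ with the same class in $K^0_{\mathrm{top}}(M)$ are isomorphic. This holds because $BU(r)\to BU$ is $(2r+1)$-connected (see \cite{Hu}, Chapter 9).
\item[(ii)] If $H^*(M,\ZZ)$ is torsion free, then the Chern character is injective on $K^0_{\mathrm{top}}(M)$, and the non-zero component of lowest degree of $\ch(\eta)$ is an integral class for every $\eta\ne0$ (see \cite{AH}, 2.5).
\end{itemize}

\begin{theorem}\label{top}
Let $X$ be a smooth complex projective variety of dimension $n$, and let $V$ be a topological complex vector bundle of rank $r\ge n$ on $X$.
\begin{itemize}
\item[(a)] $V$ has an algebraic structure if and only if its class lies in the image of $K_0(X)\to K^0_{\mathrm{top}}(X)$. In that case, if $r\ge2$, it has infinitely many non-isomorphic algebraic structures.
\item[(b)] Assume that $H^*(X,\ZZ)$ is torsion free and that its even part is generated by classes of subvarieties. Then $V$ has an algebraic structure.
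\end{itemize}
In particular, $V$ has an algebraic structure if $X$ is a projective space, a flag variety $G/P$ or a smooth projective toric variety.
\end{theorem}

\begin{proof}
(a) The condition is clearly necessary. Conversely, let $\xi\in K_0(X)$ map to $[V]$. It has rank $r\ge n$, so by Theorem \ref{main} it is the class of an algebraic vector bundle $E$. By (i), $E$ and $V$ are topologically isomorphic. The last assertion follows in the same way from Corollary \ref{many}.

(b) It suffices to show that $K_0(X)\to K^0_{\mathrm{top}}(X)$ is surjective. Let $\eta\in K^0_{\mathrm{top}}(X)$ be non-zero, and suppose that $\ch(\eta)$ begins in degree $2p$. By (ii) and the hypothesis, its first component has the form $\sum m_i[Y_i]$, with $m_i\in\ZZ$ and $Y_i$ subvarieties of codimension $p$. Now $\ch(\cO_{Y_i})$ equals $[Y_i]$ plus terms of higher degree. So the Chern character of $\eta-\sum m_i[\cO_{Y_i}]$ vanishes in degrees at most $2p$. After at most $n+1$ such steps we reach a class with zero Chern character, and this class is zero by (ii).

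The varieties in the final statement have decompositions into affine cells, so they satisfy the hypothesis of (b).
\end{proof}

We end by showing that Theorem \ref{main} is optimal in every rank.

\begin{proposition}\label{sharp}
Let $1\le r<n$, and let $E$ be a coherent sheaf on $\PP^n$ with class $r+(t-1)^{r+1}$. Let $Z$ be the closed set where $E$ is not locally free.
\begin{itemize}
\item[(a)] $Z$ is non-empty and has codimension at most $r+1$.
\item[(b)] If $Z$ has codimension $r+1$, then $E$ has homological dimension at least $2$.
\end{itemize}
\end{proposition}

\begin{proof}
The sheaf $E$ has rank $r$, and Example \ref{point} gives $c_{r+1}(E)=-r!$.

(a) Otherwise a general linear subspace $\Lambda\cong\PP^{r+1}$ is disjoint from $Z$. Then $E|_\Lambda$ is a vector bundle of rank $r$, which forces $c_{r+1}(E)=0$.

(b) Suppose that there is a locally free resolution $0\to F_1\to F_0\to E\to0$. The map $F_1\to F_0$ fails to be injective on fibres exactly along $Z$. On a general linear subspace $\Lambda\cong\PP^{r+1}$ this degeneracy locus is finite, so it has the expected codimension $\rk F_0-\rk F_1+1=r+1$. By the Thom--Porteous formula (\cite{F}, Theorem 14.4), the class $c_{r+1}([F_0]-[F_1])$ is represented on $\Lambda$ by an effective zero-cycle. Hence $c_{r+1}(E)\ge0$, a contradiction.
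\end{proof}

\begin{remark}
Part (a) shows that neither the bound $r\ge n$ nor the codimension $r+1$ in Theorem \ref{main} can be improved, and part (b) shows that the resolution cannot be shortened. Torsion free sheaves on $\PP^2$ and reflexive sheaves on $\PP^3$ have homological dimension at most $1$ and are locally free outside a finite set. So, for $(r,n)=(1,2)$, the class of Proposition \ref{sharp} contains no torsion free sheaf, and for $(r,n)=(2,3)$ it contains no reflexive sheaf. The second obstruction is Hartshorne's inequality $c_3\ge0$ for reflexive sheaves of rank $2$ on $\PP^3$ (\cite{H}, Proposition 2.6). By Theorem \ref{chern}, the Chern classes of reflexive sheaves of rank $3$ on $\PP^n$ are subject to no such inequality.
\end{remark}

\end{document}
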